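# Uniqueness of toric Einstein metrics on compact four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an effective $T^2$-action on a closed simply connected four-manifold preserves at most one Einstein metric, up to scaling and equivariant diffeomorphism. This metric has no invariant infinitesimal Einstein deformations. No assumption is made on the curvature or the Betti numbers.

## 1. Introduction

Let $M$ be a closed simply connected four-manifold with an effective $T^2$-action. An invariant Einstein metric is called *toric*. Its Einstein constant is positive by Bochner's theorem, and we normalize $\mathrm{Ric}=3g$.

**Previous results.** Liu [Liu] proved that a toric Einstein metric is determined by the action together with the quotient metric on $M/T^2$. He also classified those with nonnegative sectional curvature.

Examples with arbitrarily large $b_2$ were constructed by Li–Sun [LS], Ozuch [O], Broder–Lafuente [BL] and Chu–Stern [CS]. Li and Sun determined the diffeomorphism types that occur. They also proved compactness and defined a virtual count modulo two of the metrics for each action.

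Uniqueness and invariant infinitesimal rigidity were proved in [LS] for six manifolds: $S^4$, $S^2\times S^2$, and $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $0\le k\le3$. Uniqueness on four of them was proved independently in [BL]. These proofs show that the metric is half conformally flat or conformally Kähler, which is false for every other toric Einstein metric.

**New results.** We settle both questions in general.

**Theorem 1.** *Let $M$ be a closed simply connected four-manifold with an effective $T^2$-action.*

*(a) Any two invariant metrics with $\mathrm{Ric}=3g$ are related by a $T^2$-equivariant diffeomorphism.*

*(b) For such a metric, every invariant transverse-traceless solution of the linearized Einstein equation vanishes.*

**Corollary 2.** *Up to scaling and isometry, there are at most $3^n$ closed simply connected toric Einstein four-manifolds with Euler characteristic $n$. For every $k$, the manifold $\#k(S^2\times S^2)$ has exactly one toric Einstein metric. In particular, the metrics constructed on it in [LS], [O], [BL] and [CS] coincide.*

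The classification of these Einstein manifolds is thus reduced to deciding which actions admit a metric. We do not address that existence question.

**Method.** As in [LS], we allow cone angles along the invariant spheres and attach a flux to each sphere. We prove three facts.

1. The fluxes determine the metric (§3).
2. At fixed total flux, the logarithms of the cone angles depend strictly monotonically on the fluxes (§4).
3. The set of realized fluxes is convex (§§5–7).

Convexity in such parameters was used in the conformally Kähler case in [LS], and for Ricci-flat metrics with four fixed points in [F], following Aksteiner. Our main geometric input is a Weyl curvature estimate from [LS, BL].

## 2. Setting

### Conical metrics

Let $\Sigma$ be a polygon with closed edges $E_1,\dots,E_n$, where $n\ge4$. We regard it as a right-angled reflection orbifold. Fix vectors $v_a\in\mathbb R^2$, indexed cyclically, with consecutive ones independent.

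For $\lambda\in\mathbb R^n$, a *$\lambda$-metric* is a metric $g=h+G_{ij}d\theta^id\theta^j$ on $\Sigma^\circ\times\mathbb R^2$ with the following properties. The metric $h$ is a smooth orbifold metric, so the edges are geodesic. Near the vertex $E_a\cap E_{a+1}=\{x=y=0\}$, and near an interior point of $E_a=\{x=0\}$, the matrix $G$ in the basis $v_a,v_{a+1}$ is respectively
$$
\begin{pmatrix}x^2\gamma_{11}&x^2y^2\gamma_{12}\\ x^2y^2\gamma_{12}&y^2\gamma_{22}\end{pmatrix},
\qquad
\begin{pmatrix}x^2\gamma_{11}&x^2\gamma_{12}\\ x^2\gamma_{12}&\gamma_{22}\end{pmatrix}. \tag{2.1}
$$
The $\gamma_{ij}$ are smooth and reflection invariant, and $\gamma_{11},\gamma_{22}>0$. Finally, $|\nabla\sqrt{G(v_a,v_a)}|=e^{\lambda_a}$ along $E_a$.

Such a metric is locally a smooth four-dimensional metric. Indeed, delete all edges except $E_a$ and $E_{a+1}$, divide $\mathbb R^2$ by the lattice generated by $2\pi e^{-\lambda_a}v_a$ and $2\pi e^{-\lambda_{a+1}}v_{a+1}$, and collapse the two circles over their edges. The result is a chart $M_a\cong\mathbb C^2$ with the standard torus action, and $g$ is smooth on it.

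A *solution* is a $\lambda$-metric, for some $\lambda$, with $\mathrm{Ric}=3g$. We identify solutions related by a diffeomorphism of $\Sigma$ preserving each edge. By [Liu, §§2–3], a toric Einstein metric on $M$ with $\chi(M)=n\geq 4$ is a solution with $\lambda=0$, where the $v_a$ are primitive generators of the isotropy circles.

Put $\rho=\psi^2=\sqrt{\det G}$ and $\Phi=G/\rho$. Then $\Phi$ maps $\Sigma^\circ$ to the hyperbolic plane $\mathbb H$, with metric $g_{\mathbb H}=\frac12\operatorname{tr}(\Phi^{-1}d\Phi)^2$. Let $K$ be the curvature of $h$. The Einstein equations are [BL, §2]
$$
\Delta\rho=-6\rho,\qquad \operatorname{div}(\rho\,d\Phi)=0,\qquad
\frac{\nabla^2\psi}{\psi}=\frac{K-3}{2}\,h-\frac14\Phi^*g_{\mathbb H}. \tag{2.2}
$$
They imply $4K=|d\Phi|^2-|d\log\rho|^2$. The *fluxes* are
$$
m_a=\int_{E_a}|\nabla\rho|>0,\qquad\text{so that}\qquad \sum_a m_a=6\int_\Sigma\rho\,dA.
$$

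There are two trivial ways to change a solution.

- *Scaling* $G\mapsto e^{2t}G$ replaces $(\lambda,m)$ by $(\lambda+t\mathbf 1,e^{2t}m)$, where $\mathbf 1=(1,\dots,1)$.
- If the $v_a$ lie on only two lines, these lines alternate, and we may pull $G$ back by the linear map with eigenvalues $e^{\pm t}$ on them. This *stretch* fixes $m$ and adds $(-1)^at$ to $\lambda_a$.

In the two-line case let $V=\{w\in\mathbb R^n:\sum(-1)^aw_a=0\}$. Otherwise let $V=\mathbb R^n$. After a stretch, we can always assume $\lambda\in V$.

**Lemma 2.1.** *A nonzero section $\phi$ of $\Phi^*T\mathbb H$ with $\nabla\phi=0$ and $\phi\wedge d\Phi=0$ generates a stretch.*

*Proof.* The image of $d\Phi$ lies in a parallel line field. Hence $\Phi$ takes values in a geodesic, and $\phi$ is a constant multiple of its unit tangent. Along $E_a$, the map $\Phi$ tends to the ideal point determined by the line $\mathbb Rv_a$. So only two lines occur, and translation along the geodesic is a stretch. ∎

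### The curvature estimate

We use the following local facts from [BL, §2]; see also [LS]. The functions
$$
w_\pm=\tfrac14\big(|d\Phi|^2\pm2\operatorname{Jac}\Phi-|d\log\rho|^2-4\big)
$$
are eigenvalues of $W^\pm$. Their eigenforms are the self-dual and anti-self-dual parts of $dA$. They satisfy
$$
\Delta(\rho^{3/2}w_\pm)=\big(3+\tfrac34|d\log\rho|^2\big)\rho^{3/2}w_\pm+2\rho^{3/2}|W^\pm|^2 .
$$
Curvature is bounded, so $\rho^{3/2}w_\pm$ vanishes on $\partial\Sigma$. By the maximum principle, each $w_\pm$ is either negative on $\Sigma^\circ$ or identically zero. Since $w_++w_-=2(K-1)$, we get
$$
K\le1,\qquad \nabla^2\psi\le-\psi h. \tag{2.3}
$$
Gauss–Bonnet gives $\int K\,dA=(4-n)\pi/2\le0$, so at least one of $w_\pm$ is negative.

The interior of $\Sigma$ is geodesically convex. By (2.3), $\rho$ therefore has exactly one interior critical point $o$, which is a nondegenerate maximum. Put $\Sigma^*=\Sigma^\circ\setminus\{o\}$ and $\rho_o=\rho(o)$.

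### Structure equations

On $\Sigma^*$ define
$$
\tau=d\log\rho,\quad \sigma=*\tau,\quad \vartheta=\tau+i\sigma,\quad \mu=\rho\,\tau\wedge\sigma,
$$
$$
\varepsilon=4/|\tau|^2,\qquad \kappa=\tfrac32\varepsilon,\qquad s=1+\varepsilon .
$$
Define operators $\partial,\bar\partial$ on functions by $du=\frac12(\partial u\,\vartheta+\bar\partial u\,\bar\vartheta)$. For complex numbers write $\langle u,v\rangle=\operatorname{Re}(u\bar v)$. The first equation of (2.2) says $d(\rho\sigma)=-\kappa\mu$. We have
$$
\rho\operatorname{Re}(u\vartheta)\wedge\operatorname{Im}(v\vartheta)=\langle u,v\rangle\mu,\qquad
d\big(\rho\operatorname{Im}(u\vartheta)\big)=\operatorname{Re}(\bar\partial u-\kappa u)\,\mu. \tag{2.4}
$$

In a unitary frame of $T\mathbb H$, write $d\Phi=\frac12(A\vartheta+\bar B\bar\vartheta)$. The following quantities do not depend on the frame:
$$
C=AB,\qquad S=|A|^2+|B|^2,\qquad z=C/s,\qquad D=1-S/s+|z|^2 .
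$$
The curvature estimate says $|A|^2,|B|^2\le s$, with at least one inequality strict. Since $D=(1-|A|^2/s)(1-|B|^2/s)$, it follows that
$$
|z|<1,\qquad 0\le D\le(1-|z|)^2. \tag{2.5}
$$

In an isothermal coordinate $t$, write $h=e^{2f}|dt|^2$ and $\vartheta=p\,dt$. The first equation of (2.2) and the trace-free part of the third give
$$
d\log p-2f_t\,dt=-\tfrac14(1+C)\vartheta-\tfrac12(1+\kappa)\bar\vartheta .
$$
Set $\nu=\operatorname{Re}((C+1+2\kappa)\vartheta)$ and $\omega=\operatorname{Im}((C-1-2\kappa)\vartheta)$. The real part of the last equation, and the exterior derivative of its imaginary part, give
$$
2\,d\log(\kappa/\rho)=\nu,\qquad d\omega=-4K\,dA=(1-S/2)\,\tau\wedge\sigma. \tag{2.6}
$$
Expanding $d\nu=0$ and $d\omega$ gives $\bar\partial C=(1+2\kappa)C-S/2$. Consequently
$$
2\partial\varepsilon=\varepsilon s(3+z),\qquad
2\bar\partial z=2z-1-|z|^2+D+\varepsilon z(3-\bar z). \tag{2.7}
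$$
For the function $\Xi=|\nabla\rho|^2+4\rho^2=4\rho^2s/\varepsilon$, this yields
$$
2\,\partial\log\Xi=1-z. \tag{2.8}
$$

## 3. The fluxes determine the solution

For a solution, put $u_a=\lambda_a-\frac12\log m_a$.

**Proposition 3.1.** *Any two solutions $g^0,g^1$ satisfy*
$$
m^1\cdot(u^0-u^1)\ge0. \tag{3.1}
$$
*If $m^0=m^1$ and $\lambda^0,\lambda^1\in V$, the two solutions coincide.*

*Proof.* **The comparison map.** Map each edge of $(\Sigma,h^1)$ to the same edge of $(\Sigma,h^0)$, fixing its endpoints and matching the probability measures with densities $|\nabla\rho|/m_a$. The density vanishes simply at the endpoints, so this is a diffeomorphism of each closed edge.

The theorem of Jost and Schoen [JS] says that a finite-energy homeomorphism from a Lipschitz surface domain onto a domain with convex Lipschitz boundary can be replaced by a harmonic diffeomorphism of the interiors with the same boundary values. Let $T:(\Sigma,h^1)\to(\Sigma,h^0)$ be such an extension of our boundary map.

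By boundary regularity, $T$ is smooth up to the open edges. If $x$ is the distance to a target edge, then $|\Delta(x\circ T)|\le c\,(x\circ T)$ locally, because the edge is geodesic. Hopf's lemma gives $\operatorname{Jac}T>0$ on the open edges.

At a vertex, use reflection-symmetric isothermal coordinates, subtract a smooth extension of the boundary values, and reflect oddly. The result is a continuous $W^{1,2}$ solution of $|\Delta w|\le c(1+|\nabla w|^2)$, hence is $C^{1,\alpha}$. The differential of $T$ at the vertex is diagonal with positive entries. Rescaled Schauder estimates give $|\nabla^2T|=O(1/d)$, where $d$ is the distance to the vertex.

**A divergence identity.** Unmarked quantities refer to $g^1$. Put
$$
\psi^0\circ T=e^r\psi,\qquad \Phi'=\Phi^0\circ T,\qquad K'=K^0\circ T.
$$
Let $e^{2f}$ and $L$ be the holomorphic and antiholomorphic energy densities of $T$. Thus $|dT|^2=2(e^{2f}+L)$ and $\operatorname{Jac}T=e^{2f}-L$. The Bochner formula of [SY] is
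$$
\Delta f=K-K'(e^{2f}-L).
$$
Since $T$ is harmonic, (2.2) gives
$$
\frac{\Delta(e^r\psi)}{e^r\psi}=(K'-3)(e^{2f}+L)-\tfrac14|d\Phi'|^2,\qquad
\frac{\Delta\psi}{\psi}=K-3-\tfrac14|d\Phi|^2 .
$$

Let $\phi=\exp_\Phi^{-1}\Phi'$. Energy density is convex along geodesic homotopies in $\mathbb H$, so
$$
\mathcal E=|d\Phi'|^2-|d\Phi|^2-2\langle\nabla\phi,d\Phi\rangle\ge0 .
$$
Equality forces $\nabla\phi=0$ and $\phi\wedge d\Phi=0$. Combining these formulas with the first two equations of (2.2), we obtain
$$
-\operatorname{div}\Big(\rho\nabla(r+f)-f\nabla\rho+\tfrac12\rho\langle\phi,\nabla\Phi\rangle\Big)
=\rho\Big(|\nabla r|^2+(3-2K')L+3(e^{2f}-1-2f)+\tfrac14\mathcal E\Big). \tag{3.2}
$$
Every term on the right is nonnegative, by (2.3).

**The boundary term.** By (2.1) and the regularity of $T$, the vector field on the left is bounded, and $\rho\nabla(r+f)$ vanishes on the open edges.

Near the interior of $E_a$, use the upper half-plane model with the ideal point $\mathbb Rv_a$ at infinity. Both $\Phi$ and $\Phi'$ have smooth real part and height comparable to $1/x$. The Busemann function of this ideal point satisfies
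$$
\log\Phi(v_a,v_a)=\log\rho+2\lambda_a-2\log|\nabla\rho|+o(1). \tag{3.3}
$$
Hence $\rho\langle\phi,\nabla\Phi\rangle\to\ell\,\nabla\rho$, where $\ell=\lim\log\big(\Phi'(v_a,v_a)/\Phi(v_a,v_a)\big)$.

Let $T_\perp$ and $T_\parallel$ be the normal and tangential diagonal entries of $dT$ on the edge. Let $q=(|\nabla\rho^0|\circ T)/|\nabla\rho|$. Then $(\rho^0\circ T)/\rho\to qT_\perp$, and the choice of boundary values gives $qT_\parallel=m_a^0/m_a^1$. By (3.3),
$$
\tfrac12\ell=u_a^0-u_a^1+\tfrac12\log\operatorname{Jac}T\le u_a^0-u_a^1+f .
$$
The integral of the left side of (3.2) is $\int_{\partial\Sigma}(\ell/2-f)|\nabla\rho|$, which is therefore at most $m^1\cdot(u^0-u^1)$. This proves (3.1).

If $m^0=m^1$, exchanging the two solutions shows that equality holds in (3.1). Then $L=f=0$, so $T$ is an isometry. Also $r$ is constant, and it is zero because the fluxes agree. By Lemma 2.1 the solutions differ at most by a stretch. The stretch is trivial because $\lambda^0-\lambda^1\in V$. ∎

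Applying (3.1) to a solution and its stretches shows that $m\in V$. Differentiating (3.1) along a smooth family of solutions gives
$$
\sum_a\dot m_a=2\,m\cdot\dot\lambda. \tag{3.4}
$$

## 4. The infinitesimal inequality

A *Jacobi field* at a solution $g$ is a derivative $\dot g$ of a smooth curve of $\lambda(t)$-metrics through $g$ that satisfies the linearized Einstein equation.

**Proposition 4.1.** *If a Jacobi field satisfies $\sum\dot m_a=0$ and $m\cdot\dot\lambda=0$, then*
$$
\dot m\cdot\dot\lambda\le0 .
$$
*If equality holds, then $\dot g$ is the sum of an infinitesimal stretch (possibly zero) and $\mathcal L_Xg$, where $X$ is smooth on the closed polygon and tangent to its edges. In that case $\dot m=0$ and $\dot\lambda\in V^\perp$.*

We will write $-\dot m\cdot\dot\lambda$ as an integral of squares in which one square has the wrong sign. We then show that an infinitesimal diffeomorphism makes that square arbitrarily small.

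For any Jacobi field, define on $\Sigma^*$
$$
R=\dot\rho/\rho,\qquad k=\dot\kappa/\kappa,\qquad \phi=\dot\Phi,\qquad \dot\vartheta=Y\vartheta+\bar Z\bar\vartheta .
$$
Then $\partial R=Y+Z$ and $\dot\sigma=\operatorname{Im}((Y-Z)\vartheta)$. Variations of $T\mathbb H$-valued objects are taken covariantly.

### Step 1. A quadratic identity

Consider the one-form
$$
J_0=\langle\phi,(\rho*d\Phi)^{\cdot}\rangle-(k-R)(\rho\sigma)^{\cdot}+\tfrac12\rho R\,\dot\omega .
$$
We claim that
$$
dJ_0=\rho\big(|\nabla\phi|^2+|\phi\wedge d\Phi|^2\big)dA+Q\mu, \tag{4.1}
$$
where
$$
Q=(1+2\kappa)(|Z|^2-|Y|^2)-S|Z|^2-2\langle CY,Z\rangle-4\kappa R\operatorname{Re}Y+\kappa(k^2-2kR-R^2).
$$

Write $\nabla\phi=\frac12(\alpha\vartheta+\bar\beta\bar\vartheta)$. Then $\alpha=\dot A+AY+\bar BZ$ and $\beta=\dot B+BY+\bar AZ$. Put $I=\langle\alpha,A\rangle+\langle\beta,B\rangle$ and $\Gamma=\dot C+CY$. We find
$$
\Gamma=\alpha B+\beta A-CY-SZ,\qquad \tfrac12\dot S+S\operatorname{Re}Y=I-2\operatorname{Re}(\bar CZ).
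$$

The form $(*d\Phi)^\cdot$ is the Hodge star of the form with components $\alpha-2\bar BZ$ and $\beta-2\bar AZ$. By the linearization of $d^\nabla(\rho*d\Phi)=0$, the first term of $J_0$ therefore has differential
$$
\rho\big(|\nabla\phi|^2+|\phi\wedge d\Phi|^2\big)dA+\big(\tfrac12RI-\langle\alpha B+\beta A,Z\rangle\big)\mu .
$$
Now linearize (2.6) and $d(\rho\sigma)=-\kappa\mu$, and use (2.4). The differential of the other two terms is $\mu/2$ times
$$
\begin{aligned}
&-\big\langle\Gamma+\bar CZ+(1+2\kappa)(Y+Z)+2\kappa k,\ Y-Z+R\big\rangle+2\kappa(k-R)(k+R+2\operatorname{Re}Y)\\
&+\big\langle\Gamma-\bar CZ-(1+2\kappa)(Y-Z)-2\kappa k,\ Y+Z+R\big\rangle+R\big((2-S)\operatorname{Re}Y-\tfrac12\dot S\big).
\end{aligned}
$$
Substituting for $\Gamma$ and $\dot S$, this expression becomes $2Q+2\langle\alpha B+\beta A,Z\rangle-RI$. This proves (4.1).

### Step 2. Completing squares

Put $\zeta=1-z$, $F=\zeta+2/\zeta$ and $b=\varepsilon sF+2\varepsilon$. Define
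$$
J=J_0+2\varepsilon R\rho\,\dot\sigma+\tfrac12R^2\rho\operatorname{Im}(b\vartheta),\qquad
N=Y+\bar zZ-\frac{\varepsilon z}{1-z}R .
$$

**Lemma 4.2.** *There is a smooth function $U>0$ on $\Sigma^*$, depending only on $g$, such that*
$$
dJ=\rho\big(|\nabla\phi|^2+|\phi\wedge d\Phi|^2\big)dA+\big(sD|Z|^2+\kappa(k-sR)^2+UR^2-s|N|^2\big)\mu. \tag{4.2}
$$

*Proof.* By (2.4) and (2.7), $d(J-J_0)/\mu$ equals
$$
\begin{aligned}
&2\varepsilon(|Y|^2-|Z|^2)+\varepsilon sR\langle3+z,Y-Z\rangle-3\varepsilon^2R(k+2\operatorname{Re}Y)\\
&\qquad+R\langle b-2\varepsilon,Y+Z\rangle+\tfrac12R^2\operatorname{Re}(\bar\partial b-\kappa b).
\end{aligned}
$$
Add $Q$. The terms quadratic in $Y,Z$ sum to $sD|Z|^2-s|Y+\bar zZ|^2$. Since $F=3+z(1+z)/(1-z)$, the terms linear in $Y,Z$ sum to $2\varepsilon sR\langle z/\zeta,Y+\bar zZ\rangle$. Completing the squares gives (4.2) with
$$
U=s\varepsilon^2|z/\zeta|^2-\kappa(s^2+1)+\tfrac12\operatorname{Re}(\bar\partial b-\kappa b).
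$$

Let $F'=dF/dz=2\zeta^{-2}-1$. By (2.7), $U=\frac14\varepsilon s\,(U_0+D\operatorname{Re}F'+\varepsilon U_1)$, where
$$
\begin{aligned}
U_0&=\operatorname{Re}\big[-6+2z+F(3+\bar z)+F'(2z-1-|z|^2)\big],\\
U_1&=\operatorname{Re}\big[4|z/\zeta|^2-6+F(3+2\bar z)+F'z(3-\bar z)\big].
\end{aligned}
$$
Put $t=|\zeta|^2$ and $j=2\operatorname{Re}(1/\zeta)=1+(1-|z|^2)/t>1$. Then
$$
2\operatorname{Re}\zeta=tj,\qquad 2\operatorname{Re}(\bar\zeta/\zeta)=2t\operatorname{Re}\zeta^{-2}=tj^2-2,\qquad 2\operatorname{Re}(\bar\zeta/\zeta^2)=tj^3-3j .
$$
Substituting $z=1-\zeta$ gives
$$
\begin{aligned}
U_0&=\operatorname{Re}\big[-4+2\zeta+6/\zeta-4\bar\zeta/\zeta+2\bar\zeta/\zeta^2\big]=tj(j-1)^2,\\
U_1&=4/t-4j-4-t+\operatorname{Re}\big[6\zeta+6/\zeta+4/\zeta^2-6\bar\zeta/\zeta+2\bar\zeta/\zeta^2\big]\\
&=2(j-1)^2+t(j-1)^3>0 .
\end{aligned}
$$
Finally, $\operatorname{Re}F'=j^2-1-2/t\ge-2/t$ and $j\ge2/(1+|z|)$. By (2.5),
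$$
U_0=\frac{j(1-|z|^2)^2}{t}\ge\frac{2(1-|z|)^2}{t}\ge\frac{2D}{t}\ge-D\operatorname{Re}F' .
$$
Hence $U>0$. ∎

### Step 3. Removing the negative square

For a vector field $X$ on $\Sigma^*$, let $N_X$ be the quantity $N$ associated with the variation $\mathcal L_Xg$.

**Lemma 4.3.** *The functions $N_X$, with $X$ smooth and compactly supported in $\Sigma^*$, are dense in $L^2(s\mu;\mathbb C)$.*

*Proof.* Let $\xi=\vartheta(X)$. Since $d\vartheta=\frac12(1+\kappa)\vartheta\wedge\bar\vartheta$, Cartan's formula gives
$$
2Y=\partial\xi-(1+\kappa)\bar\xi,\qquad 2Z=\partial\bar\xi+(1+\kappa)\bar\xi,\qquad R=\operatorname{Re}\xi .
$$
The substitution $\eta=\xi+\bar z\bar\xi$ is invertible, with $(1-|z|^2)\bar\xi=\bar\eta-z\eta$. Put $\delta=D/(1-|z|^2)\ge0$. Using (2.7), we obtain
$$
2N_X=\partial\eta+\tfrac12(s+\delta)z\,\eta-c\,\bar\eta,\qquad c=\tfrac12(s+\delta)+\frac{\varepsilon}{1-z}.
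$$

Suppose the range is not dense. Then there is $w\ne0$ with $\int s^{-1}|w|^2\mu<\infty$ and $\operatorname{Re}\int wN_X\,\mu=0$ for all $X$. By (2.4), $w$ is a weak, hence smooth, solution of
$$
\partial w=\big(\kappa+\tfrac12(s+\delta)z\big)w-\bar c\,\bar w .
$$
Let $\gamma=|\nabla\rho|^4=16\rho^4/\varepsilon^2$. By (2.7), $\partial\log\gamma=1-3\varepsilon-sz$. Also $2\operatorname{Re}c\ge1+2\varepsilon+\delta$, because $|z|<1$. Therefore
$$
\operatorname{Re}(\partial-\kappa)(\gamma w^2)
=\gamma\Big(\operatorname{Re}\big[(1-\tfrac32\varepsilon+\delta z)w^2\big]-2|w|^2\operatorname{Re}c\Big)
\le-\tfrac12\varepsilon\gamma|w|^2 .
$$
Multiply by a cutoff $\chi(\rho)\ge0$ supported in $(0,\rho_o)$ and integrate using (2.4):
$$
\tfrac12\int\chi\,\varepsilon\gamma|w|^2\mu\le\int\rho|\chi'|\,\gamma|w|^2\mu .
$$
Take cutoffs equal to $1$ on intervals exhausting $(0,\rho_o)$, with $\rho(\rho_o-\rho)|\chi'|$ uniformly bounded. Since $\gamma s=|\nabla\rho|^2\,\Xi=O(\rho_o-\rho)$, the right side is bounded by a constant times a tail of $\int s^{-1}|w|^2\mu$. It tends to zero. Thus $w=0$, a contradiction. ∎

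### Step 4. Proof of Proposition 4.1

**Normalization.** Subtract $t$ times the scaling field $(\dot h,\dot G)=(0,2G)$, choosing $t$ so that $\dot\rho(o)=0$. By the two hypotheses, this increases $\dot m\cdot\dot\lambda$ by $2t^2\sum m_a$. It therefore suffices to prove the inequality and its equality case for all Jacobi fields with $\dot\rho(o)=0$.

For such a field there is a smooth orbifold vector field $X$ with $X\rho=-\dot\rho$. Near $o$, this follows from Hadamard's lemma, since the components of $d\rho$ are coordinates. Near an edge or a vertex, take a multiple of $x\partial_x$ or $x\partial_x+y\partial_y$. Elsewhere $d\rho\ne0$. Patch these fields with a partition of unity. Adding $\mathcal L_Xg$ changes neither $\dot m$ nor $\dot\lambda$, so we may assume $R\equiv0$.

Now $k=\dot h(\nabla\rho,\nabla\rho)/|\nabla\rho|^2$ is bounded. So is $Z$, whose modulus is a constant times the norm of the trace-free part of $\dot h$. Moreover $N=(\bar z-1)Z$. By (2.8), $|\tau||1-z|=2|d\log\Xi|$. This is bounded away from the vertices. At distance $d$ from a vertex it is $O(1/d)$, while $\rho=O(d^2)$. Hence $N\in L^2(s\mu)$.

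**The boundary term.** Since $R=0$,
$$
J=\tfrac12\rho*d|\phi|^2+\dot*\big(\rho\langle\phi,d\Phi\rangle-k\,d\rho\big),
$$
where $\dot *$ is the variation of the Hodge star. By (2.1), the matrix $G^{-1}\dot G$ is smooth on $\Sigma$, and hence so is $|\phi|^2$. Near the interior of $E_a$,
$$
\langle\phi,d\Phi\rangle=\tfrac12\operatorname{tr}(G^{-1}\dot G\,G^{-1}dG)=\frac{\dot\gamma_{11}}{\gamma_{11}}\frac{dx}{x}+O(1).
$$
On $E_a$ we have $\gamma_{11}=e^{2\lambda_a}h(\partial_x,\partial_x)$, so $\dot\gamma_{11}/\gamma_{11}=2\dot\lambda_a+k$. Thus $J$ tends to $2\dot\lambda_a(*d\rho)^\cdot$ on the open edge.

The form $J$ is bounded, so the vertices and the point $o$ contribute nothing to Stokes' formula. Since $\int_{E_a}*d\rho=-m_a$, we get
$$
\int_{\Sigma^*}dJ=-2\,\dot m\cdot\dot\lambda. \tag{4.3}
$$

**The inequality.** By Lemma 4.3, choose $X_j$ compactly supported in $\Sigma^*$ such that the Jacobi fields $\dot g_j=\dot g+\mathcal L_{X_j}g$ have $N_j\to0$ in $L^2(s\mu)$. Formula (4.3) holds for each $\dot g_j$, with the same right side. By (4.2),
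$$
-2\,\dot m\cdot\dot\lambda\ge-\int s|N_j|^2\mu\longrightarrow0 .
$$

**Equality.** If $\dot m\cdot\dot\lambda=0$, then (4.2) shows that $R_j$, $k_j$, $\nabla\phi_j$ and $\phi_j\wedge d\Phi$ tend to zero in $L^2_{\rm loc}(\Sigma^*)$. Since $Y_j+Z_j=\partial R_j$, $N_j\to0$ and $z\ne1$, both $Y_j$ and $Z_j$ tend to zero as distributions. So does $\dot h_j$, because $h=\frac\varepsilon4|\vartheta|^2$.

Thus $\mathcal L_{X_j}h\to-\dot h$. The Killing operator has finite type: $\nabla^2X$ is a linear expression in $X$ and $\nabla\mathcal L_Xh$. By Korn's inequality, the $X_j$ converge as distributions modulo the finite-dimensional space of Killing fields of $h$. Consequently there is a vector field $X$ on $\Sigma^*$ for which the variation $\dot g+\mathcal L_Xg$ has
$$
\dot h=0,\qquad R=0,\qquad \nabla\phi=0,\qquad \phi\wedge d\Phi=0 .
$$
By Lemma 2.1, this variation is zero or an infinitesimal stretch.

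The tensor $\mathcal L_Xh$ is smooth on the closed polygon. Integrating the finite type equation along curves therefore extends $X$ smoothly over $o$ and up to $\partial\Sigma$. Since $X\rho=0$, the field $X$ is tangent to the edges. Its flow changes neither $m$ nor $\lambda$. ∎

## 5. Deformation

**Lemma 5.1.** *A divergence-free Jacobi field with $\dot\lambda=0$ vanishes.*

*Proof.* Such a field is smooth in the charts $M_a$. Integrating the linearized scalar curvature equation gives $\int\operatorname{tr}_g\dot g\,\rho\,dA=0$, that is, $\sum\dot m_a=0$. The equality case of Proposition 4.1 applies. The stretch vanishes because $\dot\lambda=0$, so $\dot g=\mathcal L_Xg$. Integrating by parts gives $\int|\dot g|^2\rho\,dA=0$; there is no boundary term, since $\rho=0$ on $\partial\Sigma$. ∎

**Proposition 5.2.** *Every solution $g$ with $\lambda\in V$ belongs to a smooth family of solutions parametrized by the nearby $\lambda'\in V$. The map $\lambda'\mapsto m$ is a local diffeomorphism of $V$.*

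*Proof.* We use Hölder spaces of tensors of the block form $(\dot h,\dot G)$, with norms measured in relatively compact parts of the charts $M_a$. These are the tensors invariant under the torus and under $\theta\mapsto-\theta$. Elliptic theory on a closed manifold uses only local estimates, partitions of unity and integration by parts. It therefore applies here, with the measure $\rho\,dA$.

Using a partition of unity, choose $L:\Sigma\to GL_2(\mathbb R)$, depending smoothly on $\lambda'$ and equal to the identity at $\lambda'=\lambda$, with $Lv_a=e^{\lambda'_a-\lambda_a}v_a$ near $E_a$. Then $L^*(h,G)=(h,L^TGL)$ takes $\lambda$-metrics to $\lambda'$-metrics. Once the two versions of $M_a$ are identified by a constant linear map, $L^*$ is pullback by a smooth automorphism of $TM_a$.

Let $\mathcal G(g)=\mathrm{Ric}-\frac12\mathrm{Scal}\,g+3g$. This tensor is divergence free, and it vanishes exactly when $\mathrm{Ric}=3g$. For an unknown tensor $p$, put $g'=L^*(g+p)$ and consider
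$$
(L^*)^{-1}\big[\mathcal G(g')+\delta_{g'}^*\delta_{g'}(L^*p)\big]=0, \tag{5.1}
$$
where $\delta=-\operatorname{div}$. The linearization in $p$ at $(\lambda,0)$ is the self-adjoint elliptic operator $\mathcal G'+\delta^*\delta$.

If $p$ lies in its kernel, taking the divergence gives $\delta\delta^*\delta p=0$. Integrating by parts twice gives $\delta p=0$, and then $\mathcal G'p=0$. By Lemma 5.1, $p=0$. So the operator is invertible, and the implicit function theorem solves (5.1) for $\lambda'$ near $\lambda$. The solutions are smooth by ellipticity.

Taking the $g'$-divergence of the bracket in (5.1) and integrating by parts shows that its second term vanishes. Hence $g'$ is Einstein.

Finally, suppose $\dot\lambda\in V$ and $\dot m=0$. By (3.4), Proposition 4.1 applies with equality, so $\dot\lambda\in V\cap V^\perp=0$. ∎

## 6. Compactness

**Proposition 6.1.** *Let $g^j$ be solutions with $\lambda^j\to\lambda$ and $m^j\to m$, where every $m_a>0$. Then there is a solution with data $(\lambda,m)$.*

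*Proof.* We omit the index $j$. The constants $c,c'>0$ are independent of $j$ and may change from line to line.

**Bounds for $\rho$.** By (2.5) and (2.8), $0\le d\log\Xi/d\log\rho\le1$ along the gradient lines of $\rho$. These lines end at $o$, where $\Xi=4\rho_o^2$. Hence
$$
4\rho(\rho_o-\rho)\le|\nabla\rho|^2\le4\rho_o^2. \tag{6.1}
$$
In particular, gradient lines have length at most $\pi/2$, and $\operatorname{diam}\Sigma\le\pi$.

The sets $\{\rho\ge t\}$ are discs with $K\le1$. Their area $\mathcal A$ and perimeter $\mathcal P$ satisfy Bol's inequality $\mathcal P^2\ge\mathcal A(4\pi-\mathcal A)$. By (6.1) and the coarea formula, $-\mathcal A'\ge\mathcal P/(2\rho_o)$. It follows that $\mathcal A(\rho_o/2)\ge c$. Since $6\int\rho\,dA=\sum m_a$, we get $\rho_o\le c'$.

**Bounds for $G$.** Along an edge, the function $\beta=|\nabla\rho|$ satisfies $\beta''=(2K-3)\beta\le-\beta$. This is the Einstein equation in the direction of the edge [Liu, §5]. So $E_a$ has length at most $\pi$, and it contains a point with $|\nabla\rho|\ge m_a/\pi$.

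Follow the gradient line from this point to $o$. The curvature estimate gives $|d\Phi|\le|d\log\rho|+2$. Together with (3.3), this yields $\Phi(v_a,v_a)\le c'\rho_o$ at $o$, for every $a$. Since $\det\Phi=1$, we conclude that $\rho_o\ge c$ and that $\Phi(o)$ is bounded. Integrating back along gradient lines, $G$ and $G^{-1}$ are uniformly bounded on $\{\rho\ge t\}$ for each fixed $t>0$.

**Nonadjacent edges stay apart.** The flux through any level curve is at most $\sum m_a$. For $t\le\rho_o/2$, (6.1) therefore gives
$$
2\rho_o\int_{\{\rho\le t\}}\rho\,dA\le\int_{\{\rho\le t\}}|\nabla\rho|^2dA\le t\sum m_a. \tag{6.2}
$$
Suppose a simple arc of small length $\ell$ joins two nonadjacent edges through $\Sigma^\circ$. It cuts $\Sigma$ into two parts, each containing a whole edge. The connected set $\{\rho>2\rho_o\ell\}$ misses the arc, so $\rho\le2\rho_o\ell$ on one of the parts. The divergence theorem on that part, with (6.1) and (6.2), gives $\min m_a\le c'\ell$.

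Hence there is a uniform $r_0>0$ such that every closed $r_0$-ball in $\Sigma$ lies in the base of one chart $M_a$.

**Noncollapsing.** By (2.2), the convex weighted surface $(\Sigma,h,\rho\,dA)$ has four-dimensional Bakry–Émery tensor $Kh-2\nabla^2\psi/\psi\ge3h$. The weighted Bishop–Gromov inequality gives $\int_{B(x,r_0/2)}\rho\,dA\ge c$ for every $x$. By (6.2), at least half of this lower bound comes from $\{\rho\ge t\}$, for a uniform $t>0$. There $G$ and $G^{-1}$ are bounded. So the $r_0$-ball in $M_a$ about any point over $x$ has volume at least $c$.

**Curvature bound.** Suppose $\max|\mathrm{Rm}|\to\infty$, and rescale at a maximum point so that this maximum is $1$. A subsequence converges smoothly to a complete, nonflat, Ricci-flat four-manifold with Euclidean volume growth. By [CN, BKN], such a manifold is ALE, with end asymptotic to a cone $\mathbb R^4/\Pi$. The finite group $\Pi$ is nontrivial, by the rigidity case of Bishop–Gromov.

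The torus orbit through the base point is connected and has $|\mathrm{Rm}|=1$, while the curvature of the limit decays. So this orbit has bounded diameter in the rescaled metrics.

Transplant the radius function $\varrho$ of the end to $M_a$, on an annulus of large radius $r$. Each torus translate of $\varrho$ differs from $\varrho$ by $o(r)$ and has Hessian $O(1/r)$. By interpolation, its gradient differs from $\nabla\varrho$ by $o(1)$. Here $r$ is taken large first, and then $j$. The torus average of $\varrho$ thus has an invariant level set which is a radial graph over $S^3/\Pi$.

A closed connected invariant hypersurface in $M_a\cong\mathbb C^2$ lies over a circle or an arc in the quadrant. It is therefore $T^3$, $S^2\times S^1$ or $S^3$. This contradicts the fact that $\Pi$ is finite and nontrivial.

**The limit.** The curvature and all its derivatives are now uniformly bounded. The Killing fields $\partial_{\theta^i}$ and their first derivatives are bounded over $o$. By Killing transport they are bounded everywhere, together with all their derivatives.

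Reflect $\Sigma$ to a fixed closed surface, which is locally totally geodesic in the charts. The metrics $h^j$ on it have bounded curvature derivatives and diameter, and area bounded below. By equivariant Cheeger–Gromov compactness, $h^j$ and $G^j$ subconverge smoothly after diffeomorphisms.

The form (2.1) and the angle condition pass to the limit. The limit $\rho$ is a nonzero, nonnegative solution of $\Delta\rho=-6\rho$. By the maximum principle and Hopf's lemma, it is positive on $\Sigma^\circ$ and has nonzero gradient on the open edges. The limit is therefore a solution with data $(\lambda,m)$. ∎

## 7. Proofs of the main results

Let $\mathcal U\subset V$ be the set of fluxes of solutions with $\lambda\in V$. By Propositions 3.1 and 5.2, $\mathcal U$ is open in $V$, each $m\in\mathcal U$ comes from exactly one such solution, and $\lambda$ is a smooth function of $m$.

**Theorem 7.1.** *The set $\mathcal U$ is convex. If $m^0\ne m^1$ lie in $\mathcal U$ and $\sum m_a^0=\sum m_a^1$, then*
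$$
\big(\lambda(m^1)-\lambda(m^0)\big)\cdot(m^1-m^0)<0. \tag{7.1}
$$
*For every $\lambda\in\mathbb R^n$ there is at most one solution.*

*Proof.* Let $m^0,m^1\in\mathcal U$ and $m^t=(1-t)m^0+tm^1$. Suppose $m^t\in\mathcal U$ for some $t\in[0,1]$, and write $u^t=u(m^t)$.

For all $w$ in a fixed small ball about $0$ in $V$, both $m^0+w$ and $m^1+w$ lie in $\mathcal U$. Inequality (3.1) gives a constant $c'$, independent of $t$ and $w$, such that
$$
(m^i+w)\cdot u^t\ge(m^i+w)\cdot u(m^i+w)\ge-c'\quad(i=0,1),
$$
$$
m^t\cdot u^t\le m^t\cdot u^0\le c' .
$$
Taking a convex combination of the first two inequalities and subtracting the third gives $w\cdot u^t\ge-2c'$ for all such $w$. Hence $\lambda(m^t)\in V$ is bounded independently of $t$.

By Proposition 6.1, the set $\{t\in[0,1]:m^t\in\mathcal U\}$ is closed. It is also open and nonempty. Thus $\mathcal U$ is convex.

If the total fluxes agree and $m^0\ne m^1$, then (3.4) and Proposition 4.1 give $(m^1-m^0)\cdot\frac{d}{dt}\lambda(m^t)<0$. Integrating proves (7.1).

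Now take two solutions with the same $\lambda$. After a common stretch, $\lambda\in V$. Scale each solution to have total flux one. Their angle vectors become $\lambda+t_0\mathbf 1$ and $\lambda+t_1\mathbf 1$, so the left side of (7.1) is zero. Their fluxes must therefore agree. By Proposition 3.1 the scaled solutions coincide. In particular $t_0=t_1$, and the original solutions coincide. ∎

**Proof of Theorem 1.** If $\chi(M)\le3$, then $M$ is $S^4$ or $\mathbb{CP}^2$, and the metric is standard and satisfies (b) by [LS]. Part (a) follows because maximal tori in the isometry group are conjugate, and every automorphism of $T^2$ permuting the isotropy circles is induced by an isometry.

Assume $\chi(M)\ge4$. For (a), Theorem 7.1 with $\lambda=0$ gives an equivariant isometry between the principal strata of the two metrics. It extends to their metric completions, and it is smooth by the Myers–Steenrod theorem.

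For (b), split the tensor into its even and odd parts under the isometry $\theta\mapsto-\theta$. Each part is a transverse-traceless solution. The even part vanishes by Lemma 5.1.

The odd part has the form $2G_{ij}\alpha^i\,d\theta^j$, where the one-forms $\alpha^i$ are smooth on the closed polygon [Liu, §2]. The mixed Einstein equations [Liu, §3] say that the functions $\rho\,G_{ij}*d\alpha^j$ are constant. They vanish on $\partial\Sigma$, so $\alpha^i=df^i$. The odd part is then the Lie derivative of $g$ along $f^i\partial_{\theta^i}$. Being divergence free, it vanishes. ∎

**Proof of Corollary 2.** Let $D_a$ be the totally geodesic invariant sphere over $E_a$. Along $D_a$, the isotropy circle rotates a plane in each of $\Lambda^\pm$, and this plane contains the eigenform of $w_\pm$. So $W^\pm$ has eigenvalues $w_\pm,w_\pm,-2w_\pm$ there. The Gauss and normal curvatures of $D_a$ therefore satisfy $K_{D_a}\pm K^\perp=1-2w_\pm>0$.

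Integrating gives $2\pm D_a\cdot D_a>0$, so $D_a\cdot D_a\in\{-1,0,1\}$. Choose the signs of the primitive vectors successively so that $\det(v_a,v_{a+1})=1$. Then, with the usual orientation convention,
$$
v_{a-1}+v_{a+1}=-(D_a\cdot D_a)\,v_a .
$$
By [OR], the sequence of self-intersections thus determines the action, up to equivariant diffeomorphism and automorphisms of $T^2$. Theorem 1 gives the bound $3^n$.

On $\#k(S^2\times S^2)$ all self-intersections are even, hence zero. Only one action can occur, so there is at most one metric. Existence is known from [LS, O, BL, CS]. ∎

## References

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

[BL] K. Broder, R. Lafuente, *$T^2$-invariant Einstein metrics on closed 4-manifolds*, arXiv:2610.18219.

[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

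[CS] A. C.-P. Chu, D. Stern, *A variational construction for Einstein metrics on connected sums of $S^2\times S^2$*, arXiv:2610.29882.

[F] *Toric gravitational instantons with four fixed points*, arXiv:2611.05333.

[JS] J. Jost, R. Schoen, *On the existence of harmonic diffeomorphisms between surfaces*, Invent. Math. 66 (1982).

[Liu] T. Liu, *Toric Einstein 4-manifolds with non-negative sectional curvature*, arXiv:2311.04840.

[LS] M. Li, S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425.

[O] T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.

[OR] P. Orlik, F. Raymond, *Actions of the torus on 4-manifolds. I*, Trans. Amer. Math. Soc. 152 (1970).

[SY] R. Schoen, S.-T. Yau, *On univalent harmonic maps between surfaces*, Invent. Math. 44 (1978).
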